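\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25truemm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\Zur}{\breve{\Z}_p}
\newcommand{\hL}{\widehat{\Lambda}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\xx}{\boldsymbol{x}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Ind}{Ind}
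\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rank}{rank}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Local ETNC for Galois covers]
{On the local equivariant Tamagawa number conjecture for Galois covers of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Atsuta, Dainobu and Kataoka proved the local equivariant Tamagawa number conjecture (local ETNC) for Tate motives over abelian extensions of number fields, under an unramifiedness assumption at an odd prime $p$.
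We extend their theorem to bases of arbitrary dimension and to arbitrary motivic coefficients.
Namely, we prove the local ETNC for the cohomology of any finite \'etale Galois cover of a variety over a number field, with coefficients in any motivic sheaf on the base.
There is no condition on the group, on $p$, or on the reduction at $p$.
The proof combines a stationary phase formula for $(\varphi,\Gamma)$-modules with convolution of motivic sheaves on $\Gm$.
\end{abstract}

\maketitle

\section{Introduction}

The equivariant Tamagawa number conjecture (ETNC) of Burns--Flach \cite{BF01}, which refines the conjecture of Bloch--Kato \cite{BK90}, makes one prediction for a motive and another for its Kummer dual.
The functional equation should carry one to the other.
The resulting consistency condition is the local ETNC.
It asks for an integral basis of the determinant of local Galois cohomology whose period is prescribed by the $\epsilon$-constants.
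It can be stated without $L$-values, so it is meaningful even where the functional equation is unknown.

Atsuta--Dainobu--Kataoka \cite[Theorem 1.1]{ADK} recently proved the local ETNC under the following two restrictions.
\begin{itemize}
\item[(I)] The base is a number field $k$, and the motive is $\Z_p(j)$.
\item[(II)] The prime $p$ is odd and unramified in $k$, and the extension lies in $K(\mu_{p^\infty})$ for an abelian extension $K/k$ unramified above $p$.
\end{itemize}
Our purpose is to remove (I): the base will be a variety of any dimension, and the motive will be any motivic sheaf on it.
The proof needs no part of (II).

\subsection{Main result}

Let $p$ be any prime.
Let $X$ be a quasi-projective scheme over $\Q$, for instance a variety over a number field, and let $Y\to X$ be a torsor under a finite group $G$.
Let $\cM$ be a motivic sheaf on $X$ with rational coefficients, in the sense of Nori (\S\ref{ss:period}).
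Examples are $\Q(j)$ and $R^if_*\Q(j)$ for any morphism of varieties $f\colon Z\to X$.
Choose a torsion-free constructible $\Z_p$-sheaf $\cT$ such that $\cT[1/p]$ is the $p$-adic realization of $\cM$.
Then
\[
T=\RG_c(Y_{\ol\Q},\cT)
\]
is a perfect complex over $\Z_p[G]$ with an action of $G_\Q$.
For a sufficiently large finite set $S$ of primes we put
\[
\Xi_S(T)=\Big(\bigotimes_{\ell\in S}\Det^{-1}_{\Z_p[G]}\RG(\Q_\ell,T)\Big)\otimes\Det^{-1}_{\Z_p[G]}(T).
\]
The Bloch--Kato maps and the complex periods trivialize $\Xi_S(T)$ over $\C_p$.
The local ETNC (Conjecture \ref{conj}) predicts a basis whose image is given by the $\epsilon$-constants and the $\Gamma$-factors.

\begin{thm}\label{thm:main}
For all $p$, $Y\to X$, $\cM$ and $\cT$ as above, the local ETNC holds for $\RG_c(Y_{\ol\Q},\cT)$ over $\Z_p[G]$.
\end{thm}

We record three special cases.

\begin{cor}\label{cor:main}
\leavevmode
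\begin{itemize}
\item[(i)] The local ETNC holds for $\Z_p(j)$ on every finite \'etale Galois cover of quasi-projective varieties over a number field, for all $j\in\Z$ and all $p$.
\item[(ii)] For every motive $M$ over a number field $k$ and every finite Galois extension $K/k$, the local ETNC holds for $M_K$ over $\Z_p[\Gal(K/k)]$.
\item[(iii)] Conjecture 2.4 of \cite{ADK} holds for every finite abelian extension $K/k$ and every odd $p$.
For any abelian extension $K_\infty/k$ ramified at finitely many places, the bases at the finite layers form a basis of the projective limit.
\end{itemize}
\end{cor}

Part (iii) is \cite[Theorem 1.1]{ADK} without its ramification hypotheses.

The conjecture can also be stated when $G$ acts on a single motive in an arbitrary way.
In that generality we identify the exact obstruction.
It is the ratio $\Omega$ of the determinants of the complex and the $p$-adic period matrices (\S\ref{ss:period}).

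\begin{thm}\label{thm:crit}
Let $M$ be a motive over $\Q$ with an action of $G$, and let $T$ be a Galois stable projective $\Z_p[G]$-lattice in its $p$-adic realization.
The local ETNC holds for $T$ if and only if $(\Omega(M_\chi))_\chi$ is the reduced norm of a unit of $\Z_p[G]$.
This is the case if $M_{\ol\Q}$ lies in the tannakian category generated by abelian varieties.
\end{thm}

We do not prove this condition for every $M$.
It would follow from Deligne's conjecture \cite[Conjecture 6.6]{De79} that a motive of rank one over $\Q$ is a Tate twist of an Artin motive.

The proof of Theorem \ref{thm:main} treats three kinds of places.
\begin{itemize}
\item At $p$, we prove that the de Rham $\varepsilon$-isomorphism is integral (\S\ref{sec:p}).
We compute it after a highly ramified cyclotomic twist, and we remove the twist by means of Lubin--Tate characters.
\item At the other finite primes, we use a theorem of Kakde (\S\ref{sec:l}).
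\item At the archimedean place, we compare complex periods with $p$-adic periods (\S\ref{sec:arch}).
For Tate motives over number fields they agree trivially.
In general we show that twisting $\cM$ by a character $\chi$ of $G$ raises the determinant of its cohomology to the power $\chi(1)$, up to an Artin--Tate motive.
\end{itemize}

\subsection{Relation with previous works}

The closest work is \cite{ADK}, which extends Burns--Flach \cite{BF06} and Burns--Sano \cite{BS}.
For Tate motives over ramified local fields, equivariant results are due to Breuning \cite{Br04} (tame extensions, $j=1$), Bley--Cobbe \cite{BC16} (certain weakly ramified extensions, $j=1$) and Daigle--Flach \cite{DF16} (certain tame extensions, $j=2$).
The non-equivariant statement is treated by Flach--Krause--Morin \cite{FKM}.

The local statement of \S\ref{sec:p} is a consequence of the local $\varepsilon$-conjecture of Kato and Fukaya--Kato \cite{FK06}.
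The crystalline, trianguline and rank two cases of that conjecture are studied in \cite{BB08, LVZ15, Na17a, Na17b}.
These do not cover the representations that we meet, so we give a proof.
It relies on a theorem of Ishida--Nakamura \cite{IN}.
Our limit formula is modelled on Colmez's multiplicative convolution \cite{Co10}, which Nakamura \cite[\S2.3]{Na17b} proposed as a construction of $\varepsilon$-isomorphisms in any rank.
The descent from a localized Iwasawa algebra follows an idea of Ritter--Weiss \cite{RW05}.
Locally analytic Lubin--Tate characters were used for $\varepsilon$-isomorphisms in \cite{MSVW}.

Determinants of complex periods were computed by Saito--Terasoma \cite{SaT97} and Fres\'an \cite{Fr17}.
We have to control the $p$-adic periods at the same time, and so we prove an isomorphism of motives.
The argument transfers to motivic sheaves the study of determinants of Mellin transforms by Loeser--Sabbah \cite{LS91} and Gabber--Loeser \cite{GL96}.

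\subsection{Notation}

We fix an isomorphism $\C\simeq\C_p$ and put $\zeta_n=\exp(2\pi\sqrt{-1}/n)$.
The system $(\zeta_{p^n})_n$ defines $t\in B_{\dR}$.
The cyclotomic character is $\kappa$, and it has Hodge--Tate weight $1$.
The reciprocity map $\rec_\ell$ sends uniformizers to geometric Frobenius elements.
We put $\Zur=W(\ol\F_p)$.
The letter $L$ denotes a finite extension of $\Q_p$ in $\C_p$, which we enlarge when necessary.

An \emph{order} $\fA$ is either $\Z_p[G]$ or a commutative reduced finite flat $\Z_p$-algebra.
Let $\chi\colon\fA\to M_n(\OO_L)$ run over integral models of the absolutely irreducible representations of $\fA[1/p]$.
For a module or complex $T$ we put $T_\chi=\OO_L^n\otimes_\fA T$ and $V_\chi=T_\chi[1/p]$.
For a matrix $U$ we put $\Nrd(U)=(\det\chi(U))_\chi$, and for a flat $\Z_p$-algebra $R$ we put
\[
\cN(R)=\Nrd\big(\GL_\infty(R\otimes_{\Z_p}\fA)\big).
\]

Determinants are taken as in \cite[\S1.2]{FK06}; over a commutative semilocal ring they are graded invertible modules.
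A \emph{basis} is an isomorphism from the unit object.
A basis $z$ over $\fA$ induces bases $z_\chi$ over $L$, and changing $z$ multiplies $(z_\chi)_\chi$ by an arbitrary element of $\cN(\Z_p)$.
A sign $s^{\dim V}$, where $s=\pm1$ depends only on conventions, is called \emph{harmless}.
For projective $T$ such signs form the element $\Nrd(s\mid T)$ of $\cN(\Z_p)$.

\section{Formulation of the local ETNC}

\subsection{The local complexes}\label{ss:local}

Let $V$ be an $L$-representation of $G_{\Q_\ell}$, de Rham if $\ell=p$.
Let $\epsilon_\ell(V)\in\C_p^\times$ be the constant \cite{De73} of its Weil--Deligne representation.
We use the additive character with $\mathbf e_\ell(\ell^{-n})=\zeta_{\ell^n}$ and the measure giving $\Z_\ell$ volume one.

Suppose $\ell\ne p$.
Let $I$ be the inertia group and $\varphi$ the geometric Frobenius, and put $D_{\cris}(V)=V^I$.
The complex $\RG(\Q_\ell,V)$ is the fibre of $1-\varphi^{-1}$ on $\RG(I,V)$.
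Cancelling the two copies of $\RG(I,V)$ gives a trivialization $\can_\ell$ of $\Delta_\ell(V)=\Det^{-1}\RG(\Q_\ell,V)$.
We set
\[
\theta_\ell=\det(-\varphi\mid V^I)\can_\ell,\qquad \varepsilon_\ell(V)=\epsilon_\ell(V)\,\theta_\ell .
\]

Suppose $\ell=p$, and put $t_V=D_{\dR}(V)/\Fil^0$.
The exact sequence of Bloch--Kato
\begin{multline*}
0\to H^0\to D_{\cris}(V)\to D_{\cris}(V)\oplus t_V\to H^1\\
\to D_{\cris}(V^*(1))^*\oplus\Fil^0D_{\dR}(V)\to D_{\cris}(V^*(1))^*\to H^2\to0
\end{multline*}
gives $\theta_p\colon\Det^{-1}\RG(\Q_p,V)\simeq\Det D_{\dR}(V)$, normalized as in \cite[\S3.3]{Na17a}.
Let $h(V)$ be the sum of the Hodge--Tate weights.
Multiply the determinant of the comparison isomorphism by $t^{h(V)}$ and reduce modulo $t$.
This gives
\[
\per_p\colon\C_p\otimes_L\Det D_{\dR}(V)\simeq\C_p\otimes_L\Det V.
\]
Put $\Gamma^*(r)=(r-1)!$ for $r\ge1$ and $\Gamma^*(r)=(-1)^r/(-r)!$ for $r\le0$.
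Put $\Gamma^*(V)=\prod_r\Gamma^*(r)^{-1}$, where $r$ runs over the Hodge--Tate weights with multiplicity.
Then
\[
\varepsilon_p(V)=\Gamma^*(V)\,\epsilon_p(V)\,\per_p\circ\,\theta_p
\]
trivializes $\Delta_p(V)=\Det^{-1}\RG(\Q_p,V)\otimes\Det^{-1}V$ over $\C_p$.

For either kind of $\ell$, suppose that both determinants in
\begin{equation}\label{eq:euler}
\frac{\det(1-\varphi\mid D_{\cris}(V))}{\det(1-\varphi\mid D_{\cris}(V^*(1)))}
\end{equation}
are non-zero.
Then, up to a harmless sign, $\theta_\ell$ is \eqref{eq:euler} times the isomorphism given by acyclicity ($\ell\neq p$) or by $0\to t_V\to H^1\to\Fil^0\to0$ ($\ell=p$).

The maps $\varepsilon_\ell$ are multiplicative in exact sequences.
They come from maps with values in
\begin{equation}\label{eq:frob}
\{x\in\Zur\otimes_{\Z_p}L\mid(\mathrm{Frob}\otimes1)x=\det(\rec_\ell(p)\mid V)\,x\},
\end{equation}
compatibly with extension of $L$.
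See \cite[\S3]{FK06}, \cite[\S3.3]{Na17a} and \cite[\S2.1]{Na17b}.
For a complex we apply all these constructions to the cohomology groups and take alternating products.

\subsection{The period map}\label{ss:period}

Motives are Nori motives \cite{HMS17}.
Their $p$-adic realizations are de Rham, and the $p$-adic comparison is an isomorphism of tensor functors \cite[\S4]{DN18}.
Pure Nori motives are Andr\'e's motives \cite[Theorem 10.2.7]{HMS17}, so they are polarizable.

For a quasi-projective variety $Z$, let $\mathcal D(Z)$ be the bounded derived category of perverse Nori motives.
These categories are symmetric monoidal and carry the six operations.
The Betti and $p$-adic realizations commute with the operations, and are exact and faithful on the perverse hearts.
Over the base field one recovers the derived category of Nori motives.
For these results see \cite{IM24, Te, Tu}.
A \emph{motivic sheaf} is an object of $\mathcal D(Z)$ whose Betti realization is a sheaf in degree zero.

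Let $M$ be a motive over $\Q$ with coefficients in a number field $E\subset\C$.
Let $\per_\infty$ be $(2\pi\sqrt{-1})^{h(M)}$ times the determinant of the period isomorphism $\C\otimes_EM_{\dR}\simeq\C\otimes_EM_B$.
The comparison isomorphisms and $\C\simeq\C_p$ give $\per_\infty$ and $\per_p$ the same source and target.
We define
\[
\Omega(M)=\per_\infty/\per_p\in\C_p^\times .
\]
This number depends only on $\det M$, and it is multiplicative for tensor products of motives of rank one.
It equals $1$ for Artin motives and for $\Q(1)$.

\subsection{The conjecture}

Let $T$ be as in Theorem \ref{thm:main} or Theorem \ref{thm:crit}.
In both cases $H^i(T)[1/p]$ is the realization of a motive $M^i$ over $\Q$ with an action of $G$.
In the first case $M^i=H^i_c(Y,\cM)$.
Let $S$ be a finite set of primes containing $p$ and the primes at which these realizations ramify.
For each $\chi$, the maps $\theta_\ell$ and $\per_\infty$ give
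\[
\vartheta_\chi=\per_\infty\circ\bigotimes_{\ell\in S}\theta_\ell\colon\ \C_p\otimes\Xi_S(T)_\chi\xrightarrow{\sim}\C_p .
\]

\begin{conj}[local ETNC]\label{conj}
There is a basis $z$ of $\Xi_S(T)$ over $\Z_p[G]$ such that, for every $\chi$,
\[
\vartheta_\chi(z_\chi)=\Big(\Gamma^*(V_\chi)\prod_{\ell\in S}\epsilon_\ell(V_\chi)\Big)^{-1}.
\]
\end{conj}

This is the conjecture of \cite[Conjecture 8]{BF01} in the normalization of \cite[Appendix C]{PR95} and \cite[\S3]{FK06}, where the archimedean $L$- and $\epsilon$-factors have been evaluated.
The constants are computed from the $p$-adic realization, so no independence of $\ell$ is assumed.
In \S\ref{ss:adk} we check that it agrees with the formulation of \cite{ADK} in their setting.

\section{Local bases at the prime $p$}\label{sec:p}

\subsection{The statement}

In this section we drop the index $p$ from $\Delta_p$, $\varepsilon_p$, $\epsilon_p$ and $\rec_p$.

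\begin{thm}\label{thm:p}
Let $T$ be a finitely generated projective module over an order $\fA$, with a continuous action of $G_{\Q_p}$ such that $T[1/p]$ is de Rham.
Then $\Delta(T)$ has a basis $z$, and $(\varepsilon(V_\chi)(z_\chi))_\chi\in\cN(\Zur)$.
\end{thm}

We may assume that $T$ is free.
Indeed, we can add a projective complement $T'$ with trivial action.
The statement for $T'$ follows from the case $T=\fA=\Z_p$ by applying $T'\otimes_{\Z_p}-$.

We identify $\Gamma=\Gal(\Q_p(\mu_{p^\infty})/\Q_p)$ with $\Z_p^\times$, and write $\sigma_b$ for the element corresponding to $b$.
Let $[b]$ be its image in $\ol\Gamma=\Gamma/(\text{torsion})$.
Put $\Lambda_R=R[[\ol\Gamma]]=R[[\sX]]$, and let $\hL_R$ be the $p$-adic completion of $\Lambda_R[1/\sX]$.
We omit $R$ when it is the ring of integers $\OO$ of the compositum of $L$ and $\Zur[1/p]$.
We give $\hL$ the topology in which the groups $p^k\hL+\sX^k\Lambda$ form a basis of neighbourhoods of zero.

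A character $\nu$ of $\ol\Gamma$ is evaluated on $\Lambda$ by $[b]\mapsto\nu(b)^{-1}$.
Let $\cX$ be the group of characters of finite order, and $\cX_n$ the set of those of conductor $p^n$.
Limits over $\delta\in\cX$ are taken as the conductor tends to infinity.
Put
\[
\omega_m=[1+p^m]-1\quad(m\geq2),\qquad w=2(p-1),
\]
and let $\Tw$ be the automorphism $[b]\mapsto b^w[b]$ of $\hL$.
Thus $(\Tw f)(\nu)=f(\nu\kappa^{-w})$ for $f\in\Lambda$.

Nakamura \cite[\S3]{Na17a} extended $\Delta$ to analytic families of $(\varphi,\Gamma)$-modules over the Robba ring, compatibly with base change.
He also extended $\varepsilon$ to de Rham modules $D$.
The twists $D(\nu)$ define a free module $\Delta^{\Iw}(D)$ of rank one over the ring of analytic functions on the open disc $\mathcal U$ of characters of $\ol\Gamma$.
The units of this ring lie in $\Lambda[1/p]^\times$.
For a basis $e$ we put
\[
F_D(\delta)=\varepsilon(D(\delta))(e)\qquad(\delta\in\cX).
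\]
We write $F\sim F'$ if $F/F'$ is given by an element of $\Lambda[1/p]^\times$.
Such an element has constant absolute value on $\mathcal U$.

We use the following known results.
\begin{itemize}
\item[(F1)] The map $\varepsilon$ is multiplicative in exact sequences and compatible with Tate duality up to sign.
On an analytic family of rank one, it is interpolated by a trivialization of $\Delta$ (\cite[\S3.3 and Theorem 1.3]{Na17a}).
\item[(F2)] Let $N_{\rig}(D)$ be Berger's differential equation.
There is an isomorphism $\Delta^{\Iw}(N_{\rig}(D))\simeq\Delta^{\Iw}(D)$ which respects $\varepsilon$ at every de Rham character (the main theorem of \cite{IN}).
\item[(F3)] If $W$ has finite image, then $\varepsilon(W(1))$ sends a basis coming from a stable $\OO_L$-lattice to a unit.
This is Breuning's conjecture modulo torsion, \cite[Corollary 3.8]{Br04}; see \cite{IV16} for the translation.
\end{itemize}

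\subsection{A stationary phase formula}

Let $T$ be as in Theorem \ref{thm:p}, with a basis $\mathbf t=(\mathbf t_1,\dots,\mathbf t_d)$ over $\fA$.
Let $D(T)$ be its \'etale $(\varphi,\Gamma)$-module over the $p$-adic completion $\OO_{\mathcal E}$ of $\Z_p((\pi))$.
It is free over $\OO_{\mathcal E}\otimes\fA$, because it becomes free over the completed maximal unramified extension.
By \cite{CC98} it has an overconvergent basis $\mathbf b$.
Write $\mathbf b=P\mathbf t$ and put $g=\Nrd(P)$.
Each $\det V_\chi$ is the product of an unramified character and a character of $\Gamma$.
Hence $g_\chi$ is an overconvergent unit of $\OO_{\mathcal E}\otimes\OO_L$, multiplied by a unit of $\Zur\otimes\OO_L$.

Put $A_C=\Z_p[[\pi,p/\pi^C]]$.
Every overconvergent series lies in $\pi^{1-C}A_C$ for large $C$.

\begin{lem}\label{lem:bound}
For large $C$, the set $\mathcal B$ of elements of $D(T)$ with coordinates in $\pi^{-C}A_C\otimes\fA$ is stable under $\psi$ and contains $D(T)^{\psi=1}$.
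\end{lem}

\begin{proof}
The element $\pi^p/\varphi(\pi)$ is a unit of $\Z_p[[\pi,p/\varphi(\pi)^C]]$.
Therefore $\psi(\pi^{-pN}A_C)\subset\pi^{-N}A_C$.
Write $\mathbf b=Q\varphi(\mathbf b)$, so that $\psi(f\mathbf b)=\psi(fQ)\mathbf b$.
Choose $C$ such that $Q$ has entries in $\pi^{1-C}A_C\otimes\fA$.
Then $\psi(\mathcal B)\subset\mathcal B$, and $\psi(\pi^{-N}\mathcal B)\subset\pi^{1-N}\mathcal B$ for $N\ge1$.
Modulo $p^k$, every element lies in some $\pi^{-N}\mathcal B$.
So an element fixed by $\psi$ lies in $\mathcal B+p^kD(T)$ for every $k$, and hence in the compact set $\mathcal B$.
\end{proof}

Recall that $D(T)^{\psi=1}$ is the first Iwasawa cohomology group of $T$ over $\Gamma$ (\cite[Th\'eor\`eme II.1.3]{CC99}).
Let $\xx=(x_1,\dots,x_d)$ be elements of it.
Fix $m$, and let $b$ run over the integers in $[1,p^m]$ prime to $p$.
For $x\in D(T)^{\psi=1}$ put $x_b=\psi^m((1+\pi)^{-1}\sigma_b^{-1}x)\in\mathcal B$.
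Then
\begin{equation}\label{eq:dec}
x=\varphi(x)+\sum_b\sigma_b\big((1+\pi)\varphi^m(x_b)\big).
\end{equation}
Let $M_b(\pi)$ be the matrix of $((x_1)_b,\dots,(x_d)_b)$ in the basis $\mathbf b$.
We substitute $\omega_m$ for $\pi$ and define
\begin{equation}\label{eq:Rm}
\Sigma_m=\sum_b[b]\,M_b(\omega_m),\qquad
R_m=\Nrd(\rec(-p^m)\mid T)\cdot g(\omega_m)\cdot\Nrd(\Sigma_m).
\end{equation}
Twisting all the data by $\kappa^{-w}$ replaces $M_b$ by $b^wM_b$ and changes nothing else.
Since $\Tw\omega_m\equiv\omega_m\bmod p^m$, we get
\begin{equation}\label{eq:tw}
R_m(T(-w))\equiv\Tw R_m(T)\pmod{p^m}.
\end{equation}

For $\delta$ of large conductor, the cohomology of $V_\chi(\delta)$ is concentrated in degree one.
So $\wedge\xx\otimes(\wedge\mathbf t)^{-1}$ specializes to an element of $\Delta(V_\chi(\delta))$, which we again denote by $\xx$.
Boundary values are defined in Appendix \ref{app:bdry}.

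\begin{prop}\label{prop:stat}
Suppose that all Hodge--Tate weights of $T$ are $\le0$.
Up to a harmless sign, the function $\delta\mapsto\varepsilon(V_\chi(\delta))(\xx)$ has the boundary value $\lim_mR_{m,\chi}$.
\end{prop}

\begin{proof}
We may replace $(\fA,T)$ by $(\OO_L,T_\chi)$; put $V=V_\chi$.
By Lemma \ref{lem:bound}, the $R_m$ satisfy the bound required in Definition \ref{def:bdry}.
Fix a large $r$, and let $\delta\in\cX_n$ with $n=m+r$ and $m\ge r$ large.
We show that
\begin{equation}\label{eq:goal}
\varepsilon(V(\delta))(\xx)=R_m(\delta)+O(p^n),
\end{equation}
where the implied constant may depend on $r$ but not on $m$ or $\delta$.
Choose $c\in\Z_p^\times$ such that $\delta(1+y)=\zeta_{p^n}^{cy}$ whenever $v_p(y)\ge n/2$.

Let $\iota_n=\varphi^{-n}$ be the localization map to $\Q_p(\zeta_{p^n})((t))\otimes D_{\dR}(V)$, and let $\partial_0$ denote the coefficient of $t^0$.
The reciprocity law \cite[Th\'eor\`eme IV.2.1]{CC99} gives
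\[
\exp^*x(\delta)=p^{-n}\sum_{a\in(\Z/p^n)^\times}\delta(a)\,\sigma_a(\partial_0\iota_nx).
\]
We read this in $\C_p\otimes_LD_{\dR}(V)$ and insert \eqref{eq:dec}.
The term $\varphi(x)$ comes from level $n-1$, so it contributes zero.
The term of index $b$ contributes
\[
p^{-n}\delta(b)^{-1}\sum_a\delta(a)\zeta_{p^n}^a\,\sigma_a\big(\partial_0(e^{t/p^n}\iota_rx_b)\big).
\]
The last factor depends only on $a$ modulo $p^r$.
Summing over cosets of $1+p^m\Z_p$ shows that only the terms with $a\equiv-c\bmod p^r$ survive.
We also have $\sum_a\delta(a)\zeta_{p^n}^a=\epsilon(\delta^{-1})=p^n/\epsilon(\delta)$.
Hence
\begin{equation}\label{eq:exp}
\epsilon(\delta)\exp^*x(\delta)=\sum_b\delta(b)^{-1}\,\partial_0\big(e^{-ct/p^n}\sigma_{-c}\iota_rx_b\big).
\end{equation}

Choose a basis $v_i\in\Fil^{h_i}$ of $D_{\dR}(V)$ adapted to the filtration, so that $h_i\ge0$.
For $y\in\mathcal B$ we have
\[
\sigma_{-c}\iota_ry=\sum_i(y_{i,0}+y_{i,1}t+\cdots)\,t^{-h_i}v_i ,
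\]
and each coefficient is bounded independently of $y$ and $c$.
Therefore
\[
\partial_0\big(e^{-ct/p^n}\sigma_{-c}\iota_ry\big)=\sum_i\frac{(-c/p^n)^{h_i}}{h_i!}\,\big(y_{i,0}+O(p^n)\big)v_i .
\]
Here $\theta_p=\det\exp^*$ and $\Gamma^*(V)=\prod_i(-1)^{h_i}h_i!$.
Let $W$ be the Weil representation of $V$.
For large $n$, \cite[Lemme 4.16]{De73} gives $\epsilon(V(\delta))=\det W(c/p^n)^{-1}\epsilon(\delta)^d$.
As characters of $\Q_p^\times$, we have $\det V(y)=\det W(y)\,y^{-\sum h_i}$.
Combining these formulas with \eqref{eq:exp}, we obtain
\[
\varepsilon(V(\delta))(\xx)=\det V(c/p^n)^{-1}
\det\Big(\sum_b\delta(b)^{-1}M_b(\zeta_{p^r}^{-c}-1)\Big)
\frac{\sigma_{-c}\iota_r(\wedge\mathbf b)\bmod t}{\wedge\mathbf t}+O(p^n).
\]
The last fraction is $\det V(-c/p^r)\,g(\zeta_{p^r}^{-c}-1)$.
Since $\omega_m(\delta)=\zeta_{p^r}^{-c}-1$, this is \eqref{eq:goal}.
\end{proof}

\subsection{Construction of an Iwasawa function}

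Let $W$ be a representation with finite image.
For $\alpha\in\ol\Q_p^\times$, let $W_\alpha$ be its $(\varphi,\Gamma)$-module with $\varphi$ multiplied by $\alpha$.
Then $N_{\rig}(W(j))=W_{p^{-j}}$.
For every de Rham $D$, the module $N_{\rig}(D)$ is a successive extension of modules $W_\alpha$.
Indeed, by \cite[Th\'eor\`eme A]{Be08} it corresponds to the Weil--Deligne representation of $D$, whose irreducible constituents are unramified twists of representations with finite image.

\begin{lem}\label{lem:unr}
The line bundle $\Delta(W_\alpha(\nu))$ on $\mathcal U\times\Gm$ has a basis $e$ such that, for $\nu\in\cX\cup\cX\kappa^{-w}$,
\[
\varepsilon(W_\alpha(\nu))(e)=\alpha^{k(\nu)}\,\varepsilon(W(\nu))(e)
\]
with integers $k(\nu)$ which vanish on $\cX$.
\end{lem}

\begin{proof}
Fix such a $\nu$.
We claim that $\alpha\mapsto\varepsilon(W_\alpha(\nu))$ is an analytic trivialization over $\{\nu\}\times\Gm$.
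We may assume that $W$ is irreducible.
In rank one the claim is (F1).
In higher rank, $H^0$, $H^2$ and both modules $D_{\cris}$ vanish.
Then $\theta_p=\det\exp^*$ is induced by $\iota_n$, which is defined on the family, and the $\epsilon$-constant is a monomial in $\alpha$.
This proves the claim.
A unit on $\Gm$ is a monomial, so the integers $k(\nu)$ exist for any basis $e$.

Let $B\subset\mathcal U$ be a closed disc around $\mathbf 1$, and let $B_n=B\times\{|p|^n\le|\alpha|\le|p|^{-n}\}$.
After a finite extension of $L$, line bundles on $B_n$ are trivial \cite[Theorem 3.25]{vdP82}.
A unit on $B_n$ is the product of a unit on $B$, a power of $\alpha$, and a series $1+\sum_{i\ne0}a_i\alpha^i$ in which the sum has norm $<1$.
So we can choose bases on the $B_n$ whose successive ratios are of the last type.
These bases converge on every $B_n$ to a basis over $B\times\Gm$.
We normalize it by prescribing its restriction to $\alpha=1$ and requiring $k(\mathbf 1)=0$.
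It is then unique.
Hence the bases for the various $B$ descend to $L$ and glue.

By (F2) we have $F_{W(1)}\sim p^{-k}F_W$.
By (F3) and duality, $|F_{W(1)}|$ and $|F_W|$ are constant on $\cX$.
Thus $k$ is constant on $\cX$, and so it is zero there.
\end{proof}

\begin{prop}\label{prop:U}
Let $D$ be de Rham, and let $e$ be a basis of $\Delta^{\Iw}(D)$.
\begin{itemize}
\item[(i)] There is a unique $U_D\in\Lambda[1/p]^\times$ such that $F_D(\delta)/U_D(\delta)\to1$.
\item[(ii)] The number $\rho(D)=F_D(\mathbf 1)/U_D(\mathbf 1)$ is multiplicative in exact sequences and depends only on the semisimplified Weil representation of $D$.
It is invariant under unramified twists, and it equals $1$ in rank one.
Moreover $\rho(D(\delta))\to1$.
\item[(iii)] Let $D$ come from $V_\chi$, for any free $T$ as in Theorem \ref{thm:p}.
Write $\xx=a\,e$ with $a$ in the fraction field of $\Lambda$.
Then $a\,U_D=\lim_mR_{m,\chi}$ up to a harmless sign.
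\end{itemize}
\end{prop}

\begin{proof}
(i) Uniqueness follows from the Weierstrass preparation theorem.
By (F1), (F2) and Lemma \ref{lem:unr}, we have
\begin{equation}\label{eq:red}
F_D\sim\prod F_W ,
\end{equation}
where the product is over the graded pieces $W_\alpha$ of $N_{\rig}(D)$.
So we may assume that $D=W$.
By Proposition \ref{prop:stat}, the function $F_W$ has a boundary value $F_W^\partial$.
As $|F_W|$ is constant, Lemma \ref{lem:bdry} shows that $F_W^\partial\ne0$.
By \eqref{eq:tw} we have $F^\partial_{W(-w)}=\Tw F^\partial_W$ for the twisted basis.
By \eqref{eq:red} we have $F_{W(-w)}\sim F_W$.
Hence $\Tw F_W^\partial/F_W^\partial\in\Lambda[1/p]^\times$, and Lemma \ref{lem:ext} gives $F_W^\partial\in\Lambda[1/p]^\times$.
By Lemma \ref{lem:bdry} we can take $U_W=F_W^\partial$.

(ii) The function $F_D/U_D$ depends only on the class of $F_D$ under $\sim$.
So the first assertions follow from \eqref{eq:red} and (F1).
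Uniqueness in (i) gives $\rho(D(\delta))=F_D(\delta)/U_D(\delta)$, which tends to $1$.

(iii) If the weights are $\le0$, this is Proposition \ref{prop:stat}.
In general, by \eqref{eq:tw}, it suffices to prove that
\[
u(D)=U_{D(-w)}/\Tw U_D
\]
equals $1$ for all $D$, where we use corresponding bases.
The element $u(D)$ is multiplicative in $D$.
By (F2), applied on both $\cX$ and $\cX\kappa^{-w}$, it equals $u(N_{\rig}(D))$.
So we may take $D=W_\alpha$.
If $|\alpha|=1$, then $W_\alpha$ is a Galois representation, and $u(W_\alpha)=1$ by the case already treated and \eqref{eq:tw}.
For arbitrary $\alpha$, Lemma \ref{lem:unr} now gives
\[
u(W_\alpha)(\delta)\,\alpha^{-k(\delta\kappa^{-w})}\to1 .
\]
Taking $\alpha=p$, we see that $k(\delta\kappa^{-w})$ is eventually constant.
Taking $\alpha=1+p$, we see that the constant is zero.
Hence $u(W_\alpha)=1$.
\end{proof}

\subsection{Integrality}

\begin{prop}\label{prop:int}
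Let $T$ be free and as in Theorem \ref{thm:p}.
Then $\Delta(T)$ has a basis $z$, and $\big(\rho(V_\chi)^{-1}\varepsilon(V_\chi)(z_\chi)\big)_\chi\in\cN(\Zur)$.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the Iwasawa cohomology complex of $T$ over $\ol\Gamma$.
It is perfect over $\Lambda_\fA$.
Let $\mathsf S$ be a simple right $\fA$-module.
By local duality and the Euler characteristic formula, $\mathsf S\otimes^{\mathbb L}_\fA\mathcal C$ is, after inverting $\sX$, a vector space over $\F_p((\sX))$ of dimension $d\dim\mathsf S$ placed in degree one.
This has two consequences.
First, $\mathcal C$ has class $-d[\Lambda_\fA]$ in $K_0(\Lambda_\fA)$, so $\Det^{-1}\mathcal C\otimes\Det^{-1}T$ has a basis $e$ over $\Lambda_\fA$.
Secondly, $\hL_\fA\otimes\mathcal C$ is a free module of rank $d$ in degree one.

The map $D(T)^{\psi=1}\to H^1(\mathcal C)$ has cokernel finitely generated over $\Z_p$, since second Iwasawa cohomology groups are so.
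Thus we can choose $\xx$ which maps to a basis of $H^1(\hL_\fA\otimes\mathcal C)$.
Then $\xx$ and $e$ differ by an element of $K_1(\hL_\fA)$.
Let $U_\chi$ be the function attached to $e_\chi$ in Proposition \ref{prop:U}.
Part (iii) of that proposition gives
\begin{equation}\label{eq:lim}
(U_\chi)_\chi=a^{-1}\lim_mR_m\qquad\text{with }a\in\cN(\hL_{\Z_p}).
\end{equation}
In particular $U_\chi\in\Lambda[1/p]\cap\hL=\Lambda$.
The same holds for $T^*(1)$, so duality shows that $U_\chi\in\Lambda^\times$.

It follows that $\Nrd(\Sigma_m)$ is a unit for large $m$, and so $\Sigma_m\in\GL_d(\hL_\fA)$.
Let $R$ be the $p$-adic completion of $\Zur\otimes\OO_{\mathcal E}$.
Lemma \ref{lem:fix} gives $g\in\cN(R)$.
By \eqref{eq:Rm} we conclude that $R_m\in\cN(\hL_{\Zur})$ for large $m$.
Now \eqref{eq:lim} and Lemma \ref{lem:const} give $(U_\chi(\mathbf 1))_\chi\in\cN(\Zur)$.
This is the assertion for the specialization $z$ of $e$.
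\end{proof}

\subsection{The interpolation property}

To finish the proof of Theorem \ref{thm:p}, we show that $\rho=1$.
Let $K/\Q_p$ be an extension of degree $d$ and put $\mathsf U=\OO_K^\times$.
Fix a uniformizer $\varpi$ and a Lubin--Tate group for it, with compatible primitive $\varpi^n$-torsion points $z_n$.
We regard characters $\nu$ of $\mathsf U$ as characters of $G_K$ through the Lubin--Tate character, and we put $V_\nu=\Ind_K^{\Q_p}L(\nu)$.

\begin{prop}\label{prop:LT}
If $\eta\ne\mathbf 1$ is a character of $\mathsf U$ of finite order, then $\rho(V_\eta)=1$.
\end{prop}

\begin{proof}
Let $\mathfrak Y$ be the rigid space over $\C_p$ of locally $K$-analytic characters of $\mathsf U$ which agree with $\eta$ on the torsion subgroup $\mu_K$.
The logarithm embeds $\mathsf U/\mu_K$ with finite index in a fractional ideal of $K$.
The locally $K$-analytic characters of that ideal form an open disc \cite[Theorem 3.6]{ScT01}.
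Hence $\mathfrak Y$ is an irreducible curve.

Call $\nu=\eta'x^r\in\mathfrak Y$ \emph{special} if $\eta'\ne\mathbf 1$ has finite order and $r$ is a positive multiple of $\#\mu_K$.
Here $x\colon\mathsf U\to K^\times$ is the inclusion.
For such $\nu$, the representation $V_\nu$ is de Rham with weights $(r,0,\dots,0)$.
Its Weil representation is induced from the character of $K^\times$ which is $\eta'$ on $\mathsf U$ and sends $\varpi$ to $\varpi^{-r}$.
So $\rho(V_\nu)=\rho(V_{\eta'})$, and $H^0$, $H^2$ and both modules $D_{\cris}$ vanish.
Below, $c_r$ denotes non-zero constants which depend on $r$ but not on $\eta'$.

\emph{Step 1.}
Put $\mathbb T=\Ind_K^{\Q_p}\Z_p[[\mathsf U]]$, with the tautological action, and let $z$ be a basis of $\Delta(\mathbb T)$.
Apply Proposition \ref{prop:int} to the quotients $\Z_p[\mathsf U/\mathsf U']$ with $\mathsf U'$ open.
We obtain $E\in\Zur[[\mathsf U]]^\times$ such that
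\begin{equation}\label{eq:E}
\varepsilon(V_\nu)(z)=\rho(V_\nu)E(\nu)
\end{equation}
for all $\nu$ of finite order.
For special $\nu$, apply the same proposition to the image of $\Z_p[[\mathsf U]]$ in $\Z_p[\mathsf U/\mathsf U']\times\OO_L$, where the second map is $\nu$.
It shows that $\varepsilon(V_\nu)(z)/\rho(V_\nu)\equiv E(\nu)$ modulo the ideal generated by $\nu(\mathsf U')-1$.
Shrinking $\mathsf U'$, we get \eqref{eq:E} for special $\nu$ as well.

\emph{Step 2.}
At a special point, $H^1$ of $\mathbb T$ and of its Kummer dual commute with specialization.
Choose classes $y_1,\dots,y_d\in H^1(\Q_p,\mathbb T)$ which give a basis at one special point $\nu_0$.
Choose a norm compatible system $u$ of principal units in the Lubin--Tate tower whose specializations $u_\nu\in H^1(\Q_p,V_\nu^*(1))$ satisfy $\exp^*u_{\nu_0}\ne0$.

Coset representatives of $G_K$ give a basis of $\mathbb T$, the first vector corresponding to the trivial coset.
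For $\nu\in\mathfrak Y$, the Sen operator of $V_\nu$ takes values in the first coordinate line.
The class $y_i$ defines an extension of the trivial representation by $V_\nu$.
Apply the Sen operator of this extension to a lift of $1$, and let $s_i(\nu)\in\C_p^{d-1}$ consist of the last $d-1$ coordinates of the result.
The Sen operator varies analytically in families \cite{Se88, BeC08}.
Hence
\[
J(\nu)=\det\big(\langle y_i(\nu),u_\nu\rangle,\ s_i(\nu)\big)_{1\le i\le d}
\]
is analytic on $\mathfrak Y$, where $\langle\ ,\ \rangle$ is the Tate pairing.

Let $\nu$ be special.
In $H^1(\Q_p,B_{\dR}^+\otimes V_\nu)$ we have $y_i(\nu)=\exp^*(y_i(\nu))\log\kappa$, by \cite[II, \S1]{Ka93}.
So $s_i(\nu)$ is the vector of periods of $\exp^*y_i(\nu)$ modulo $t$.
The kernel of $\exp^*$ is the line $\exp(t_{V_\nu})$.
On it, pairing with $u_\nu$ corresponds to pairing $t_{V_\nu}$ with $\exp^*u_\nu$.
Let $Q(\nu)\in\C_p$ be the first coordinate of the period of $t^{1-r}\exp^*u_\nu$ modulo $t$.
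Computing in a basis of $H^1$ whose first vector lies in $\exp(t_{V_\nu})$, we find
\begin{equation}\label{eq:J}
Q(\nu)\,\varepsilon(V_\nu)(y_1\wedge\dots\wedge y_d)=c_r\,\epsilon(V_\nu)\,J(\nu).
\end{equation}

\emph{Step 3.}
Let $\varpi^n$ be the conductor of $\eta'$, let $\varpi^f$ generate the different of $K$, and put $\mathbf e_K=\mathbf e_p\circ\Tr$.
In the following sums $a$ runs over $(\OO_K/\varpi^n)^\times$.
Inductivity of $\epsilon$-constants gives
\[
\epsilon(V_\nu)=c_r\,\varpi^{-rn}\sum_a\eta'(a)^{-1}\mathbf e_K(a\varpi^{-n-f}).
\]
Let $g_u$ be the Coleman power series of $u$, and let $\partial$ be the invariant derivation.
Kato's explicit reciprocity law \cite[II, Theorem 2.1.7]{Ka93} gives
\[
Q(\nu)=c_r\,\varpi^{-rn}\sum_a\eta'(a)^{-1}(\partial^r\log g_u)([a]z_n).
\]
By \cite[Theorems 2.3 and 3.6]{ScT01}, there are a constant $\Omega_K\ne0$ and a locally $K$-analytic distribution $\mu$ on $\OO_K$ such that
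\[
(\partial^r\log g_u)([a]z_n)=\int_{\OO_K}(\Omega_Kx)^r\,\mathbf e_K(ax\varpi^{-n-f})\,d\mu(x).
\]
Therefore $Q(\nu)=c_r\,\epsilon(V_\nu)\,\mu(\nu)$, where $\mu(\nu)=\int_{\mathsf U}\nu\,d\mu$ is analytic on $\mathfrak Y$ and non-zero at $\nu_0$.
The element $y_1\wedge\dots\wedge y_d$ is a meromorphic multiple of $z$.
Thus \eqref{eq:E} and \eqref{eq:J} give a non-zero meromorphic function $\Theta$ on $\mathfrak Y$ with
\[
\Theta(\eta'x^r)=c_r\,\rho(V_{\eta'})
\]
at the special points outside a divisor.
For fixed $\eta'$ the points $\eta'x^r$ lie in an affinoid, so only finitely many $r$ are excluded.

\emph{Step 4.}
Let $\xi$ be a character of $\mathsf U/\mu_K$ of finite order with $\eta\xi\ne\mathbf 1$.
The function $\Theta(\xi\nu)/\Theta(\nu)$ takes the value $\rho(V_{\eta\xi})/\rho(V_\eta)$ at infinitely many points $\eta x^r$.
Hence it is a constant $\beta(\xi)$, and $\beta(\xi\xi')=\beta(\xi)\beta(\xi')$ whenever the three terms are defined.

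For $\delta\in\cX$ of large conductor, let $\xi_\delta$ be the restriction of $\delta\circ N_{K/\Q_p}$ to $\mathsf U$.
Proposition \ref{prop:U}(ii) gives
\[
\rho(V_\eta)\beta(\xi_\delta)=\rho(V_\eta(\delta))\to1 .
\]
The same holds for $\delta^2$, and $\beta(\xi_{\delta^2})=\beta(\xi_\delta)^2$.
Hence $\rho(V_\eta)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:p}]
By Propositions \ref{prop:int} and \ref{prop:U}(ii), it is enough to show that $\rho(W)=1$ for a ramified irreducible $W$ with finite image $H$.
Let $A$ be the last non-trivial term of the derived series of the inertia subgroup of $H$.
It is abelian and normal, and $W^A=0$.
By Clifford theory, $W$ is induced from a representation $W'$ of a subgroup $H'\supset A$ on which $A$ acts by a character $\lambda\ne\mathbf 1$.
Apply Brauer's theorem to $H'/\ker\lambda$, in which the image of $A$ is central, and take $\lambda$-isotypic parts.
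This writes $W$ as an integral combination of representations induced from characters that extend $\lambda$.
Such characters are ramified, so Proposition \ref{prop:LT} applies to them after an unramified twist.
\end{proof}

\section{Local bases at the other primes}\label{sec:l}

\begin{thm}\label{thm:l}
Let $\ell\ne p$, and let $T$ be a finitely generated projective $\Z_p[G]$-module with a continuous action of $G_{\Q_\ell}$.
Then $\Delta_\ell(T)$ has a basis $z$, and $(\varepsilon_\ell(V_\chi)(z_\chi))_\chi\in\cN(\Zur)$.
\end{thm}

\begin{proof}
The complex $\RG(I,T)$ is perfect over $\Z_p[G]$, so $\can_\ell$ is defined integrally.
The corresponding basis satisfies $\varepsilon_\ell(V_\chi)(z_\chi)=\epsilon_0(V_\chi)$, where $\epsilon_0(V)=\epsilon_\ell(V)\det(-\varphi\mid V^I)$.
The image $H$ of $G_{\Q_\ell}$ in $\mathrm{Aut}(T)$ is a $p$-adic Lie group.
Kakde \cite{Kak14}, extending Yasuda \cite{Ya09}, proved that there is an element of $K_1(\Zur[[H]])$ whose value at each continuous representation $V$ of $H$ is $\epsilon_0(V)$.
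Its image under the map $K_1(\Zur[[H]])\to K_1(\Zur[G])$ defined by $T$ has reduced norm $(\epsilon_0(V_\chi))_\chi$.
\end{proof}

\section{Archimedean considerations}\label{sec:arch}

\subsection{The statement}

In the setting of Theorem \ref{thm:main}, put
\[
N_\chi=\bigotimes_i\det\big(H^i_c(Y,\cM)_\chi\big)^{(-1)^i}.
\]
This is a motive of rank one over $\Q$ with coefficients in a number field.

\begin{thm}\label{thm:det}
The motive $N_\chi\otimes N_{\mathbf 1}^{-\chi(1)}$ is a Tate twist of an Artin motive.
Consequently $\Omega(N_\chi)=s^{\chi(1)}$ for a sign $s$ independent of $\chi$.
\end{thm}

Say that a motive over $\ol\Q$ is of \emph{abelian type} if it lies in the tannakian category generated by abelian varieties.

\begin{lem}\label{lem:AT}
Let $N$ be a motive over $\Q$ of rank one over a number field $E$.
If $N_{\ol\Q}$ is of abelian type, then $N$ is a Tate twist of an Artin motive.
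\end{lem}

\begin{proof}
The Hodge filtration of the $E$-line $N_{\dR}$ has a single jump.
After a Tate twist, all classes in $N_B$ are therefore Hodge classes.
Hodge classes on abelian varieties are motivated \cite[Th\'eor\`eme 0.6.2]{An96}, so $N_{\ol\Q}$ is then a sum of unit objects.
Hence $N$ is an Artin motive \cite[Theorem 9.1.16]{HMS17}.
\end{proof}

In the rest of this section, varieties and coefficients are over $\ol\Q$.
Let $\mathcal P$ be the group of motives of rank one modulo those of abelian type, written additively.
For $\cK\in\mathcal D(Z)$, let $\cl(Z,\cK)\in\mathcal P$ be the class of $\det\RG_c(Z,\cK)$.
It is additive in triangles.
It vanishes for an Artin local system on a curve, because the weight graded pieces of the cohomology of a curve are of abelian type.

\subsection{Kummer twists on $\Gm$}

For $a\in\Q/\Z$, let $\cL_a$ be the motivic Kummer sheaf on $\Gm$ with monodromy $\exp(2\pi\sqrt{-1}a)$.
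It is a summand of the direct image of the unit object under a power map.

\begin{prop}\label{prop:kummer}
For every $\cK\in\mathcal D(\Gm)$, the class $\cl(\Gm,\cK\otimes\cL_a)$ is independent of $a$.
\end{prop}

We use the following facts on a perverse sheaf $\mathcal F$ on $\C^\times$ and local systems $\cL$ of rank one.
The Euler characteristic $e(\mathcal F)$ is non-negative and equals $e(\mathcal F\otimes\cL)$.
The irreducible objects with $e=0$ are the $\cL[1]$.
We have $H^i_c(\mathcal F\otimes\cL)=0$ for $i\ne0$, unless $\cL^{-1}[1]$ is a quotient of $\mathcal F$.
Finally, an irreducible $\mathcal F$ with $e(\mathcal F)=1$ is hypergeometric \cite[Theorems 3.7.1 and 5.3.1]{Katz90}.
This means that it is a multiplicative $!$-convolution of a skyscraper sheaf and of sheaves $j_!(\cL(x)\otimes\cL'(1-x))[1]$, where $j$ is the inclusion of $\Gm\setminus\{1\}$.

Betti realizations of motives have quasi-unipotent local monodromy.
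So, for their constituents, all the local systems of rank one in these descriptions have finite order.

\begin{proof}
By additivity we may assume that $\cK$ is a simple perverse motive.
Write $\cK_B$ for its Betti realization.

We begin with a remark.
Let $\mathcal H$ be a perverse motive such that $\mathcal H_B$ is irreducible and embeds in $\cK_B$.
The motive $C=H^0(\Gm,\mathcal Hom(\mathcal H,\cK))$ has realization $\Hom(\mathcal H_B,\cK_B)$, and there is no cohomology in negative degrees.
Adjunction gives a morphism $\mathcal H\otimes C\to\cK$.
Its realization is non-zero and injective, so
\begin{equation}\label{eq:iso}
\cK\simeq\mathcal H\otimes C .
\end{equation}

\emph{Case 1.}
Suppose that $\cK_B$ has a subobject or a quotient of the form $\cL[1]$.
By \eqref{eq:iso} or its dual, $\cK\simeq\cL_b[1]\otimes C$.
The cohomology of $\cK\otimes\cL_a$ is either zero, or $C$ and $C(-1)$ in consecutive degrees.
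So the class is zero for all $a$.

We exclude Case 1 from now on.
Then $\RG_c(\Gm,\cK\otimes\cL_a)$ is concentrated in degree zero and has rank $n=e(\cK_B)\geq1$.

\emph{Case 2.}
Suppose that $n=1$.
Exactly one constituent of $\cK_B$ has $e\neq0$.
Since Case 1 is excluded, $\cK_B$ is irreducible, and hence hypergeometric.
The convolution which describes it defines a perverse motive $\mathcal H$, and \eqref{eq:iso} holds with $C$ of rank one.
By the K\"unneth formula, $\RG_c(\Gm,\mathcal H\otimes\cL_a)$ is a tensor product of cohomology groups of Artin local systems on curves.
So $\cl(\Gm,\cK\otimes\cL_a)$ is the class of $C$ for every $a$.

\emph{Case 3.}
For general $n$, let $\mathrm m\colon\Gm^n\to\Gm$ be the multiplication.
The symmetric group acts on $\mathrm m_!(\cK^{\boxtimes n})$.
Let $\cK'$ be the summand on which it acts by the sign.
Since $\mathrm m^*\cL_a=\cL_a^{\boxtimes n}$, the K\"unneth formula gives
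\begin{equation}\label{eq:wedge}
\RG_c(\Gm,\cK'\otimes\cL_a)\simeq\textstyle\bigwedge^nH^0_c(\Gm,\cK\otimes\cL_a).
\end{equation}
It is therefore enough to prove the proposition for $\cK'$.

In the Betti realization, \eqref{eq:wedge} holds also for a local system $\cL$ of rank one and infinite order.
For such $\cL$, the perverse cohomology sheaves of $\cK'_B\otimes\cL$ have no $H^q_c$ for $q\ne0$.
Hence
\[
\dim H^i_c(\cK'_B\otimes\cL)=e({}^pH^i\cK'_B).
\]
By \eqref{eq:wedge}, these non-negative numbers have sum $1$.
So every simple constituent of every ${}^pH^i\cK'$ has $e\le1$, and falls under Case 1 or Case 2.
\end{proof}

\subsection{The proof of Theorem \ref{thm:det}}

We claim that
\begin{equation}\label{eq:artin}
\cl(Z,\cK\otimes\mathcal V)=\rank(\mathcal V)\,\cl(Z,\cK)
\end{equation}
for every $Z$, every $\cK\in\mathcal D(Z)$ and every Artin local system $\mathcal V$ of constant rank.
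We use induction on $\dim Z$, the case of dimension zero being clear.
By additivity we may shrink $Z$, and in particular assume that it is smooth and connected.

By Brauer's theorem in degree zero \cite[Proposition 1.5]{De73}, the virtual local system $\mathcal V-\rank(\mathcal V)\cdot\mathbf 1$ is an integral combination of terms $q_*(\mathcal V'-\mathbf 1)$.
Here $q$ is finite \'etale and $\mathcal V'$ has rank one.
By the projection formula we may thus assume that $\mathcal V$ has rank one.
After shrinking $Z$ again, Kummer theory gives $\mathcal V=f^*\cL_a$ for some $f\colon Z\to\Gm$.
Then Proposition \ref{prop:kummer} gives
\[
\cl(Z,\cK\otimes\mathcal V)=\cl(\Gm,f_!\cK\otimes\cL_a)=\cl(\Gm,f_!\cK)=\cl(Z,\cK).
\]
This proves \eqref{eq:artin}.

Apply \eqref{eq:artin} to $\cM$ and to the local system on $X_{\ol\Q}$ defined by $Y$ and $\chi$.
Together with Lemma \ref{lem:AT}, it gives the first assertion.
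Hence $\Omega(N_\chi)=\Omega(N_{\mathbf 1})^{\chi(1)}$.
The motive $N_{\mathbf 1}$ has rank one and rational coefficients.
It is pure, and a polarization identifies its square with a Tate motive.
So $\Omega(N_{\mathbf 1})=\pm1$. \qed

\section{Proof of Theorem \ref{thm:main}}

\subsection{The construction of the basis}

\begin{lem}\label{lem:dev}
The complex $\RG_c(Y_{\ol\Q},\cT)$ is obtained by finitely many shifts and cones from Galois stable projective $\Z_p[G]$-lattices in realizations of motives.
\end{lem}

\begin{proof}
The complex is $\RG(\ol X_{\ol\Q},\mathcal F)$, where $\ol X$ is a compactification of $X$ and $\mathcal F$ is the extension by zero of the direct image of $\cT|_Y$.
The sheaf $\mathcal F$ is a lattice in a motivic sheaf, and its stalks are free over $\Z_p[G]$.
We prove the lemma for $\RG(Z_{\ol\Q},\mathcal F)$, for all $Z$ and all such $\mathcal F$, by induction on $n=\dim Z$.

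By Mayer--Vietoris we may assume that $Z$ is affine.
The basic lemma of Beilinson and Nori \cite[\S2.5]{HMS17} gives an open immersion $u$ over $\Q$, with complement of dimension $<n$, such that $H^i(Z_{\ol\Q},u_!u^*\mathcal F/p)=0$ for $i\ne n$.
So $\RG(Z_{\ol\Q},u_!u^*\mathcal F)$ is a $\Z_p$-free module in degree $n$.
It is perfect over $\Z_p[G]$, and hence projective.
The induction hypothesis applies to the complement.
\end{proof}

\begin{prop}\label{prop:basis}
Let $T$ be as in Theorem \ref{thm:main} or Theorem \ref{thm:crit}, and put $N_\chi=\bigotimes_i\det(M^i_\chi)^{(-1)^i}$.
There is a basis $z$ of $\Xi_S(T)$ such that, for all $\chi$,
\[
\Gamma^*(V_\chi)\prod_{\ell\in S}\epsilon_\ell(V_\chi)\cdot\vartheta_\chi(z_\chi)=\Omega(N_\chi).
\]
\end{prop}

\begin{proof}
The maps $\varepsilon_\ell$ are multiplicative, so the conclusions of Theorems \ref{thm:p} and \ref{thm:l} are preserved by shifts and cones.
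By Lemma \ref{lem:dev}, each $\Delta_\ell(T)$ has a basis $z_\ell$ with $\varepsilon_\ell(z_\ell)\in\cN(\Zur)$.
Put $\xi=\prod_{\ell\in S}\varepsilon_\ell(z_\ell)$.
By \eqref{eq:frob}, the Frobenius of $\Zur$ multiplies $\xi$ by
\[
\Big(\prod_{\ell\in S}\det(\rec_\ell(p)\mid V_\chi)\Big)_\chi .
\]
This is $1$ by the global reciprocity law, since $p$ is positive and is a unit outside $S$.
So $\xi$ lies in the centre of $\Q_p[G]$, and Lemma \ref{lem:fix} gives $\xi\in\cN(\Z_p)$.
We can therefore modify $z=\bigotimes_\ell z_\ell$ so that $\xi=1$.
The left side of the asserted formula is obtained from $\xi_\chi$ by replacing $\per_p$ with $\per_\infty$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:crit}}

By Proposition \ref{prop:basis}, Conjecture \ref{conj} is equivalent to $(\Omega(N_\chi))_\chi\in\cN(\Z_p)$.
As $\Z_p[G]$ is semilocal, $\cN(\Z_p)=\Nrd(\Z_p[G]^\times)$.
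Together with Lemma \ref{lem:AT}, this proves Theorem \ref{thm:crit}.
In the setting of Theorem \ref{thm:main}, Theorem \ref{thm:det} gives $(\Omega(N_\chi))_\chi=\Nrd(\pm1)$. \qed

\subsection{The case of number fields}\label{ss:adk}

Parts (i) and (ii) of Corollary \ref{cor:main} are the cases $\cT=\Z_p(j)$ and $X=\Spec k$ of Theorem \ref{thm:main}.
We prove (iii).

Take $Y=\Spec K$, $X=\Spec k$ and $\cT=\Z_p(j)$ with $j\ge1$.
By \cite[Proposition 2.8]{ADK}, we may use the set of all places above $S\cup\{\infty\}$.
Then their module $\Xi^{\mathrm{loc}}_{K/k,S}(j)$ is $\Xi_S(T)$, and $V_\chi=\Ind_k^\Q(\chi^{-1})(j)$.
We compare the two trivializations, using the notation of \cite{ADK}.

By \cite[Lemma 5.5]{ADK}, their period map has determinant $A(k,\chi,j)(2\pi\sqrt{-1})^{-jr_k}\per_\infty$.
Inductivity and duality of Gauss sums give
\[
\prod_\ell\epsilon_\ell(V_\chi)^{-1}=\pm\chi(c)\,|D_k|^{j-\frac12}N(\mathfrak f_\chi)^{j-1}(\sqrt{-1})^{r_\C(k)}\tau_k(\chi).
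\]
Here the sign is independent of $\chi$, and $c\in G$ is the transfer of complex conjugation.
By \eqref{eq:euler}, our local map at a place $v$ is theirs multiplied by
\[
\frac{1-\chi(v)N(v)^{-j}}{1-\chi^{-1}(v)N(v)^{j-1}},
\]
except when $j=1$ and $\chi$ is trivial on the decomposition group of $v$.

In the exceptional case, let $w\mid v\mid\ell$, and let $f$ denote residue degrees.
Write $\Ind_{k_v}^{\Q_\ell}\Q_p(1)=\Q_p(1)\oplus V'$.
On $V'$, formula \eqref{eq:euler} gives the factor $(1-N(v)^{-1})/((1-\ell^{-1})f(k_v/\Q_\ell))$.
On $\Q_p(1)$, their map for $K_w$ is $f(K_w/\Q_\ell)^{-1}$ times their map for $\Q_\ell$.
Our map is the latter multiplied by $s_\ell(1-\ell^{-1})$, for a constant $s_\ell\in\Q_p^\times$ independent of $K/k$.
So the factor at $v$ is
\[
s_\ell\,f(K_w/k_v)(1-N(v)^{-1})=s_\ell\,\frac{1-N(v)^{-1}}{\chi(\delta_v(K/k)^\#)} .
\]
Insert these formulas in the functional equation \cite[Theorem 5.3]{ADK}.
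The two conjectures then agree up to a unit of $\Z_p[G]$ and, for $j=1$, up to the factor $\prod_{\ell\in S}s_\ell^{n_\ell(\chi)}$.
Here $n_\ell(\chi)$ is the number of exceptional places above $\ell$.

It remains to see that $s_\ell=1$.
Let $K/\Q$ be cyclic of degree $p^n$ and unramified at $p$.
Both conjectures hold for it, by Theorem \ref{thm:main} and \cite[Theorem 1.1]{ADK}.
So the last factor lies in $\Z_p[G]^\times$ for every admissible $S$.
Given $\ell\ne p$, choose $K$ in which $\ell$ is inert, and compare sets $S$ with and without $\ell$.
We get $1+(s_\ell-1)e_G\in\Z_p[G]$, that is, $s_\ell\equiv1\bmod p^n$.
As $n$ is arbitrary, $s_\ell=1$.
Choosing $K$ in which $p$ is inert now gives $s_p=1$.

Finally, the bases at the finite layers of $K_\infty/k$ are unique, and they are compatible by \cite[Proposition 2.6]{ADK}. \qed

\appendix

\section{Reduced norms}

\begin{lem}\label{lem:fix}
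Let $R$ be a complete discrete valuation ring with uniformizer $p$ and with a lift of Frobenius.
Let $\widehat{R^{\mathrm{ur}}}$ be its completed maximal unramified extension.
An element of $\cN(\widehat{R^{\mathrm{ur}}})$ which lies in the centre of $R[1/p]\otimes\fA$ belongs to $\cN(R)$.
\end{lem}

\begin{proof}
This is clear for commutative $\fA$, so let $\fA=\Z_p[G]$.
Write the element as $\Nrd(P)$.
Approximate $P$ by a matrix $P'$ over a finite unramified Galois extension $R'/R$.
Then $\Nrd(P)/\Nrd(P')$ is central over $R'$ and close to $1$.
Extracting a $\chi(1)$-th root in each component, we see that it is the reduced norm of a central unit of $R'[G]$.
So $\Nrd(P)$ is an element of $\cN(R')$ fixed by $\Gal(R'/R)$.
Taylor's fixed point theorem, in the form \cite[Theorem 1.2]{CPT11}, states that $\cN(R')^{\Gal(R'/R)}=\cN(R)$.
\end{proof}

\begin{lem}\label{lem:const}
Suppose that $(U_\chi)_\chi$, with all $U_\chi\in\Lambda^\times$, is a limit of elements of $\cN(\hL_{\Zur})$.
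Then $(U_\chi(\mathbf 1))_\chi\in\cN(\Zur)$.
\end{lem}

\begin{proof}
Fix $k$ and put $R=(\Zur\otimes\fA)/p^k$.
There is $B\in\GL_n(R((\sX)))$ such that each $\det\chi(B)$ is a unit of $(\OO/p^k)[[\sX]]$ with constant term $U_\chi(\mathbf 1)$.
Choose $a$ such that $\sX^aB$ has entries in $R[[\sX]]$.
Its cokernel $Q$ is finitely generated over $R$.
It is projective, being the kernel of a surjection between two copies of the free module $(R((\sX))/R[[\sX]])^n$.
The variable $\sX$ acts on $Q$ by a nilpotent endomorphism $\mathsf n$, and $Q$ is also the cokernel of $\sX-\mathsf n$ on $Q[[\sX]]$.
The localization sequence gives
\[
[\sX^aB]=[\sX-\mathsf n]\,[B^+]\quad\text{in }K_1(R((\sX))),
\]
with $B^+$ invertible over $R[[\sX]]$.
The determinant of $\sX-\mathsf n$ at $\chi$ is a distinguished polynomial.
By the uniqueness of Weierstrass factorization, $\det\chi(B)=\det\chi(B^+)$.

Putting $\sX=0$, we see that $(U_\chi(\mathbf 1))_\chi$ is congruent modulo $p^k$ to an element of $\cN(\Zur)$.
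This group is open in the group of central units of $\Zur[1/p]\otimes\fA$, as in the previous proof.
So it is closed, and the lemma follows.
\end{proof}

\section{Boundary values}\label{app:bdry}

We use the notation of \S\ref{sec:p}.
Let $B_{C,m}\subset\hL$ be the set of sums $\sum_{i\ge0}p^i\omega_m^{-C(i+1)}f_i$ with $f_i\in\Lambda$.
For $\delta\in\cX_{m+r}$ we have $|\omega_m(\delta)|=|\zeta_{p^r}-1|$.
So these sums can be evaluated on $\cX_{m+r}$ once $r$ is large in terms of $C$.

\begin{defn}\label{def:bdry}
Let $F$ be a $\C_p$-valued function defined on almost all of $\cX$.
We say that $F$ \emph{has a boundary value} if there are $C$ and elements $R_m\in p^{-C}B_{C,m}$ such that, for every large $r$,
\[
\lim_{m\to\infty}\ \max_{\delta\in\cX_{m+r}}|F(\delta)-R_m(\delta)|=0 .
\]
We then put $F^\partial=\lim_mR_m\in\hL[1/p]$.
\end{defn}

\begin{lem}\label{lem:bdry}
The limit $F^\partial$ exists and depends only on $F$.
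The map $F\mapsto F^\partial$ is a ring homomorphism, and it is the identity on the fraction field of $\Lambda$.
We have $F^\partial=0$ if and only if $F(\delta)\to0$.
\end{lem}

\begin{proof}
We may ignore the factor $p^{-C}$.
Suppose first that $E_m\in B_{C,m}$ approximate the zero function.
We claim that for every $k$
\begin{equation}\label{eq:small}
E_m\in p^k\hL+\omega_m^k\Lambda\qquad(m\gg0).
\end{equation}

The element $\Phi_n=\omega_n/\omega_{n-1}$ has simple zeros exactly on $\cX_n$, and its values on the rest of $\cX$ divide $p$.
Choose $c$ such that the discriminant of $\OO/\Zur$ divides $p^c$.
The ring $\Lambda/\Phi_n$ is the tensor product of $\OO$ with a discrete valuation ring over $\Zur$, so it contains $p^c$ times its normalization.
Hence an element of $\Lambda$ whose values on $\cX_n$ are divisible by $p^s$ lies in $(\Phi_n,p^{s-c})$.

Put $k'=k(c+2)+1$, and choose a large $r$ with $p^r\ge Ck'+k$.
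Write $\omega_m^{Ck'}E_m=H+p^{k'}H'$ with $H\in\Lambda$ and $H'\in B_{C,m}$.
For large $m$, the values of $H$ on $\cX_{m+r+1},\dots,\cX_{m+r+k}$ are divisible by $p^{k'-1}$.
Divide successively by the corresponding $\Phi_n$, losing at most $p^{c+1}$ each time.
We get $H\in(p^k,\Phi_{m+r+1}\cdots\Phi_{m+r+k})$.
Each of these $\Phi_n$ lies in $(p,\omega_m^{p^r})$.
So $H\in(p^k,\omega_m^{p^r})$, which proves \eqref{eq:small}.

Apply \eqref{eq:small} to $R_m-R_{m-1}$, and to the difference of two approximating sequences.
It shows that $F^\partial$ exists and is well defined, and that $R_m-F^\partial\in p^k\hL+\omega_m^k\Lambda$ for large $m$.
Sums and products of approximating sequences are approximating sequences.
An element of the fraction field of $\Lambda$ approximates itself, by Weierstrass preparation and because $\sX$ divides $\omega_m$.

If $F(\delta)\to0$, we can take $R_m=0$.
Conversely, suppose $F^\partial=0$.
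Since $\Lambda\cap p^k\hL=p^k\Lambda$, we have $B_{C,m}\cap p^k\hL\subset p^k\omega_m^{-Ck}B_{C,m}$.
So $R_m\in\omega_m^k\Lambda+p^k\omega_m^{-Ck}B_{C,m}$ for large $m$.
For a fixed large $r$, the values of such elements on $\cX_{m+r}$ tend to zero uniformly as $k\to\infty$.
Hence $F(\delta)\to0$.
\end{proof}

\begin{lem}\label{lem:ext}
If $F\in\hL[1/p]^\times$ and $\Tw F/F\in\Lambda[1/p]^\times$, then $F\in\Lambda[1/p]^\times$.
\end{lem}

\begin{proof}
We have $\Tw(1+\sX)=u(1+\sX)$ with $u\in1+p\Z_p$ of infinite order.
Put $h=(1+\sX)F'/F$, so that $\Tw h-h\in\Lambda[1/p]$.
Consider the continuous function
\[
\phi_h(y)=\mathrm{Res}\big((1+\sX)^{y-1}h\,d\sX\big)\qquad(y\in\Z_p).
\]
It vanishes identically if and only if $h\in\Lambda[1/p]$, and $\phi_{\Tw h}(y)=u^{-y}\phi_h(y)$.
Thus $(u^{-y}-1)\phi_h(y)=0$ for all $y$.
By continuity $\phi_h=0$, so $h\in\Lambda[1/p]$.

Write $F=\sX^aF_+F_-$, where $F_+\in\Lambda[1/p]^\times$ and $F_-$ is a series in $\sX^{-1}$ with constant term $1$ which is congruent to $1$ modulo the maximal ideal of $\OO$.
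Then $a/\sX+F_-'/F_-$ is a power series.
This forces $a=0$ and $F_-=1$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{An96} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).
\bibitem{ADK} M.~Atsuta, N.~Dainobu, T.~Kataoka, \emph{On the local equivariant Tamagawa number conjecture for Tate motives}, arXiv:2512.14247.
\bibitem{BB08} D.~Benois, L.~Berger, \emph{Th\'eorie d'Iwasawa des repr\'esentations cristallines II}, Comment. Math. Helv. 83 (2008).
\bibitem{Be08} L.~Berger, \emph{\'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es}, Ast\'erisque 319 (2008).
\bibitem{BeC08} L.~Berger, P.~Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).
\bibitem{BC16} W.~Bley, A.~Cobbe, \emph{Equivariant epsilon constant conjectures for weakly ramified extensions}, Math. Z. 283 (2016).
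\bibitem{BK90} S.~Bloch, K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, 1990.
\bibitem{Br04} M.~Breuning, \emph{Equivariant local epsilon constants and \'etale cohomology}, J. London Math. Soc. 70 (2004).
\bibitem{BF01} D.~Burns, M.~Flach, \emph{Tamagawa numbers for motives with (non-commutative) coefficients}, Doc. Math. 6 (2001).
\bibitem{BF06} D.~Burns, M.~Flach, \emph{On the equivariant Tamagawa number conjecture for Tate motives II}, Doc. Math. Extra Vol. (2006).
\bibitem{BS} D.~Burns, T.~Sano, \emph{On functional equations of Euler systems}, preprint, 2020.
\bibitem{CC98} F.~Cherbonnier, P.~Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. 133 (1998).
\bibitem{CC99} F.~Cherbonnier, P.~Colmez, \emph{Th\'eorie d'Iwasawa des repr\'esentations $p$-adiques d'un corps local}, J. Amer. Math. Soc. 12 (1999).
\bibitem{CPT11} T.~Chinburg, G.~Pappas, M.~J.~Taylor, \emph{$K_1$ of a $p$-adic group ring I. The determinantal image}, J. Algebra 326 (2011).
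\bibitem{Co10} P.~Colmez, \emph{$(\varphi,\Gamma)$-modules et repr\'esentations du mirabolique de $\GL_2(\Q_p)$}, Ast\'erisque 330 (2010).
\bibitem{DF16} J.~Daigle, M.~Flach, \emph{On the local Tamagawa number conjecture for Tate motives over tamely ramified fields}, Algebra Number Theory 10 (2016).
\bibitem{DN18} F.~D\'eglise, W.~Nizio\l, \emph{On $p$-adic absolute Hodge cohomology and syntomic coefficients I}, Comment. Math. Helv. 93 (2018).
\bibitem{De73} P.~Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. 349, 1973.
\bibitem{De79} P.~Deligne, \emph{Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales}, Proc. Sympos. Pure Math. 33, Part 2, 1979.
\bibitem{FKM} M.~Flach, A.~Krause, B.~Morin, \emph{The de Rham and the syntomic logarithm}, preprint.
\bibitem{Fr17} J.~Fres\'an, \emph{Periods of Hodge structures and special values of the gamma function}, Invent. Math. 208 (2017).
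\bibitem{FK06} T.~Fukaya, K.~Kato, \emph{A formulation of conjectures on $p$-adic zeta functions in noncommutative Iwasawa theory}, Proc. St. Petersburg Math. Soc. XII, 2006.
\bibitem{GL96} O.~Gabber, F.~Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996).
\bibitem{HMS17} A.~Huber, S.~M\"uller-Stach, \emph{Periods and Nori motives}, Springer, 2017.
\bibitem{IN} T.~Ishida, K.~Nakamura, \emph{Local $\varepsilon$-conjecture and $p$-adic differential equations}, arXiv:2302.09744.
\bibitem{IM24} F.~Ivorra, S.~Morel, \emph{The four operations on perverse motives}, J. Eur. Math. Soc. 26 (2024).
\bibitem{IV16} D.~Izychev, O.~Venjakob, \emph{Equivariant epsilon conjecture for 1-dimensional Lubin--Tate groups}, J. Th\'eor. Nombres Bordeaux 28 (2016).
\bibitem{Kak14} M.~Kakde, \emph{Kato's local epsilon conjecture: $l\neq p$ case}, J. London Math. Soc. 90 (2014).
\bibitem{Ka93} K.~Kato, \emph{Lectures on the approach to Iwasawa theory for Hasse--Weil $L$-functions via $B_{\dR}$, I}, Lecture Notes in Math. 1553, 1993.
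\bibitem{Katz90} N.~M.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, 1990.
\bibitem{LVZ15} D.~Loeffler, O.~Venjakob, S.~L.~Zerbes, \emph{Local epsilon isomorphisms}, Kyoto J. Math. 55 (2015).
\bibitem{LS91} F.~Loeser, C.~Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. 66 (1991).
\bibitem{MSVW} M.~Malcic, R.~Steingart, O.~Venjakob, M.~Witzelsperger, \emph{$\epsilon$-isomorphisms for rank one $(\varphi,\Gamma)$-modules over Lubin--Tate Robba rings}, preprint, 2024.
\bibitem{Na17a} K.~Nakamura, \emph{A generalization of Kato's local $\varepsilon$-conjecture for $(\varphi,\Gamma)$-modules over the Robba ring}, Algebra Number Theory 11 (2017).
\bibitem{Na17b} K.~Nakamura, \emph{Local $\varepsilon$-isomorphisms for rank two $p$-adic representations of $\Gal(\ol\Q_p/\Q_p)$ and a functional equation of Kato's Euler system}, Camb. J. Math. 5 (2017).
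\bibitem{PR95} B.~Perrin-Riou, \emph{Fonctions $L$ $p$-adiques des repr\'esentations $p$-adiques}, Ast\'erisque 229 (1995).
\bibitem{vdP82} M.~van der Put, \emph{Cohomology on affinoid spaces}, Compositio Math. 45 (1982).
\bibitem{RW05} J.~Ritter, A.~Weiss, \emph{Toward equivariant Iwasawa theory, IV}, Homology Homotopy Appl. 7 (2005).
\bibitem{SaT97} T.~Saito, T.~Terasoma, \emph{Determinant of period integrals}, J. Amer. Math. Soc. 10 (1997).
\bibitem{ScT01} P.~Schneider, J.~Teitelbaum, \emph{$p$-adic Fourier theory}, Doc. Math. 6 (2001).
\bibitem{Se88} S.~Sen, \emph{The analytic variation of $p$-adic Hodge structure}, Ann. of Math. 127 (1988).
\bibitem{Te} L.~Terenzi, \emph{Tensor structure on perverse Nori motives}, arXiv:2401.13547.
\bibitem{Tu} S.~Tubach, \emph{On the Nori and Hodge realisations of Voevodsky motives}, arXiv:2309.11999.
\bibitem{Ya09} S.~Yasuda, \emph{Local constants in torsion rings}, J. Math. Sci. Univ. Tokyo 16 (2009).

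\end{thebibliography}

\end{document}
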